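\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\err}{O\!\left(\log\log|t|^{-1}\right)}

\begin{document}

\begin{abstract}
We prove that, for every genus $g\ge 2$ and every number $n$ of marked points, all but finitely many nonhyperelliptic components of meromorphic differential strata are of general type and satisfy the Green--Griffiths--Lang conjecture. In fact, a single proper closed subset of $\overline{M}_{g,n}$ contains the entire curves, and the subvarieties not of general type, of all strata of $k$--differentials at once.
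\end{abstract}

\title{Hyperbolicity of Meromorphic Differential Strata}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Fix integers $g\ge 2$ and $n\ge 1$. We work over $\CC$, and write $\Mcal_{g,n}$ for the moduli stack of pointed curves and $M_{g,n}$ for its coarse space. A \textit{signature} is a vector $\mu\in\ZZ^n$ whose entries add up to $k(2g-2)$ for some $k\in\ZZ$. It defines the closed subset
$$\PP\Omega_g(\mu):=\left\{[C,p_1,\dots,p_n]\in M_{g,n}:\Ocal_C\left(\sum_{i=1}^n\mu_ip_i\right)\cong\omega_C^{\otimes k}\right\},$$
which differs from $M_{g,n}$ when $\mu\ne0$. This is a stratum of $k$--differentials or, for $k=0$, a double ramification locus. We call $\mu$ \textit{meromorphic} if $k=1$, no entry vanishes and some entry is negative. The components of the meromorphic strata have dimension $2g-3+n$ and were classified in \cite{Boi}. A component is \textit{hyperelliptic} if it consists of hyperelliptic curves with an anti--invariant differential. We set $\|\mu\|=\max_i|\mu_i|$.

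\vspace{0.5em}
The birational geometry of strata has so far been studied on the model of $\overline{M}_g$, which is unirational in small genus and of general type in large genus \cite{HM}. The odd spin moduli spaces follow this pattern \cite{FV}. Holomorphic strata of small genus are uniruled \cite{Bar,Bud}, and several series of holomorphic strata of large genus are of general type \cite{Gen,CCM,BCM}.

\vspace{0.5em}
Meromorphic strata have a second way of becoming large, since there are infinitely many of them for given $g$ and $n\ge2$. Carasca and Robu \cite{CR} proved that they are unirational for $2\le g\le5$ when the total order of the poles is small. This raises the question of what happens when the orders grow. Apart from what can be pulled back along a forgetful map, we know of no answer in the literature for $g\ge 2$. We show that the strata then become as far from unirational as possible, in the following sense.

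\begin{definition}\label{def: hyp}
A reduced projective scheme $X$ is \textit{hyperbolic modulo} a Zariski closed set $Z$ if
\begin{enumerate}[label=\textbf{(\alph*)}]
\item\label{gt} every irreducible subvariety $V\subset X$ with $\dim V>0$ and $V\not\subset Z$ is of general type,
\item\label{kob} the Kobayashi pseudodistance satisfies $d_X(x,y)>0$ for all $x\notin Z$ and $y\ne x$, and
\item\label{pic} every holomorphic map from the punctured disc $\Delta^*$ to $X$ whose image is not contained in $Z$ extends to the disc $\Delta$.
\end{enumerate}
\end{definition}

Condition \ref{kob} forces every \textit{entire curve}, that is, every nonconstant holomorphic map $\CC\to X$, to land in $Z$. The conjectures of Green--Griffiths \cite{GrGr} and Lang \cite{Lan} predict that a variety of general type satisfies \ref{gt} and \ref{kob} for some $Z\subsetneq X$. All closures below are taken in the coarse space $\overline{M}_{g,n}$, so curves are allowed to cross both the boundary and the orbifold locus. Here is our main result.

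\begin{theorem}\label{thm: main}
For every $g\ge2$ there is an integer $R=R(g)$ with the following property. If $\mu\in\ZZ^n$ is a meromorphic signature with
$$\|\mu\|>(Rn)^n,$$
then the closure of every nonhyperelliptic component of $\PP\Omega_g(\mu)$ is hyperbolic modulo a proper closed subset. In particular, for fixed $g$ and $n$, all but finitely many nonhyperelliptic components are of general type and satisfy the Green--Griffiths--Lang conjecture.
\end{theorem}

The exceptional set can be described, and it does not depend on $\mu$. The \textit{degree} of an algebraic subgroup $G$ of a principally polarised abelian variety $(A,\Theta)$ is the number $\Theta^{\dim G}\cdot G$. Let $\Ncal_R\subset M_{g,n}$ be the closed locus where $\Jac(C)$ has a nonzero proper abelian subvariety of degree at most $R$, and consider the proper closed subset
$$Z_{g,n}:=\partial\overline{M}_{g,n}\ \cup\ \Ncal_R\ \cup\bigcup_{0<\|\nu\|\le(Rn)^n}\PP\Omega_g(\nu)\ \subset\ \overline{M}_{g,n}.$$

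\begin{theorem}\label{thm: uniform}
The integer $R=R(g)$ can be chosen so that, for all $n$, all $k$ and all signatures $\mu\neq0$, the closure of $\PP\Omega_g(\mu)$ is hyperbolic modulo $Z_{g,n}$. Furthermore, if $f$ is a nonconstant map from a smooth projective curve $S$ to this closure and $f(S)\not\subset Z_{g,n}$, then the Hodge class satisfies
$$\deg f^*\lambda\le R\,(2g(S)-2).$$
\end{theorem}

This is an Arakelov inequality without the usual term counting singular fibres. The same method gives a finiteness statement in the spirit of Mazur's torsion theorem. For a closed subset $X\subset M_{g,n}$, define its \textit{lattice of relations} by
$$\Lambda(X):=\{\mu:X\subset\PP\Omega_g(\mu)\}\subset\ZZ^n.$$

\begin{theorem}\label{thm: lattices}
Let $V\not\subset\Ncal_R$ run through the irreducible positive dimensional subvarieties of $M_{g,n}$ which are not of general type, or whose closure contains a Zariski dense entire curve. Then only finitely many lattices $\Lambda(V)$ occur.
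\end{theorem}

Two lines of earlier work are close to these theorems. The first shows that compactified moduli spaces become hyperbolic once a high level structure is added \cite{Nad,Rou,Bru}, or, for Hilbert modular varieties, a torsion point of high order \cite{BT}. From it we take the idea of multiplying a negatively curved metric by the norm of a form that vanishes to high order at the boundary. A meromorphic signature is a primitive relation, however, and supplies no torsion point of high order. The second line is the Lang--Silverman lower bound for heights over function fields of curves, proved by Hindry--Silverman \cite{HS} for elliptic curves and by Looper--Yap \cite{LY} in general, with another proof by Gao--Gu \cite{GaGu}. Evaluating a determinant of sections at small points is the idea of \cite{LY}, and the count on infinitesimal neighbourhoods in Lemma \ref{lem: vanishing} has a counterpart in \cite{GaGu}. For rational and elliptic curves $V$ with simple nonisotrivial Jacobian, Theorem \ref{thm: lattices} can also be approached through those papers. They do not treat entire curves or the Kodaira dimension of higher dimensional bases.

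\vspace{0.5em}
The proof consists of the following steps.

\vspace{0.5em}
\textbf{(1)} A tangent space computation shows that a nonhyperelliptic component satisfies no relation other than the multiples of $\mu$, and that its very general Jacobian is simple.

\vspace{0.5em}
\textbf{(2)} We choose a nonzero integer vector $v$ of bounded size close to the line $\RR\mu$. On the stratum, the corresponding section $P_v$ of the Jacobian has very small Betti form. It replaces the missing torsion point.

\vspace{0.5em}
\textbf{(3)} A determinant of theta functions at multiples of $P_v$ gives a function $\phi$ which is almost plurisubharmonic and has a logarithmic pole wherever the Jacobian has bad reduction.

\vspace{0.5em}
\textbf{(4)} We multiply a geometric mean of the Siegel and Weil--Petersson metrics by $e^\phi$. The product is negatively curved and has no poles, which gives \ref{kob} and \ref{pic}.

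\vspace{0.5em}
\textbf{(5)} The same construction with volume forms gives a big line bundle in a tensor power of the cotangent bundle of a subvariety, and \ref{gt} follows from a theorem of Campana and P\u{a}un.

\begin{remark}
The hypotheses are needed.
\begin{enumerate}[label=$\roman*)$]
\item Hyperelliptic components are unirational, see \cite[Section 2.3]{CCM}. In genus $1$, the strata of signature $(a,1,-a-1)$ are all birational to the rational surface $M_{1,2}$.
\item The exceptional set can meet the interior. Every stratum of even signature $(2a,2b,-2c)$ contains the unirational locus of hyperelliptic curves with three marked Weierstrass points.
\item For $g\ge3$ and $\mu=(a,-a,1^{2g-2})$, the simple zeroes move in a pencil. Hence the stratum is covered by curves of genus bounded independently of $a$, and it becomes uniruled if the labels of the zeroes are forgotten.
\end{enumerate}
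We do not compute $R$, and we make no claim about signatures with $\|\mu\|\le(Rn)^n$.
\end{remark}

\section{The Independence of the Zeroes and Poles}

Theorem \ref{thm: uniform} says nothing about a component that lies inside $Z_{g,n}$. The next result excludes this possibility for large $\mu$.

\begin{theorem}\label{thm: indep}
Let $\mu$ be a meromorphic signature and let $W$ be a nonhyperelliptic component of $\PP\Omega_g(\mu)$. Then
\begin{enumerate}[label=\textbf{(\roman*)}]
\item $\Lambda(W)=\ZZ\mu$, and
\item the Jacobian of a very general point of $W$ is simple.
\end{enumerate}
\end{theorem}
\begin{proof}
We work on the stack, and first recall the tangent spaces of strata (cf. \cite{Pol}). For any signature $\nu$, the stratum is the zero locus of a section of the universal Jacobian. At a point with $k$--differential $\xi$, the derivative of this section is, up to sign, the map
$$H^1\left(C,T_C\left(-\textstyle\sum p_i\right)\right)\to H^1(C,\Ocal_C),\qquad (\zeta_{ab})\mapsto\left(\operatorname{Lie}_{\zeta_{ab}}\xi/\xi\right).$$
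Indeed, on the first order deformation glued by the vector fields $\zeta_{ab}$, the local copies of $\xi$ differ by the units $1+\varepsilon\operatorname{Lie}_{\zeta_{ab}}\xi/\xi$. Integrating by parts, the Serre dual map is, again up to sign,
$$D_\xi:H^0(\omega_C)\to H^0\left(\omega_C^2\left(\textstyle\sum p_i\right)\right),\qquad\alpha\mapsto\alpha\cdot d\log(\alpha^k/\xi).$$
From now on $\xi$ has signature $\mu$. Then $D_\xi(\alpha)=\xi\cdot d(\alpha/\xi)$, and this map is injective because $\xi$ has a pole. Hence $W$ is smooth of codimension $g$, and its conormal space is the image of $D_\xi$.

\vspace{0.5em}
\textbf{(i)} Suppose that $\nu\in\Lambda(W)\setminus\ZZ\mu$. Subtracting a multiple of $\mu$, we may assume that $\sum\nu_i=0$. Fix any point of $W$ and a nonconstant function $f$ with divisor $\sum\nu_ip_i$. The image $H^0(\omega_C)\cdot df/f$ of $D_f$ is conormal to $W$ and has dimension $g$, so it equals the image of $D_\xi$. This says that the space of rational functions
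$$E=\{\alpha/\xi:\alpha\in H^0(\omega_C)\}$$
is stable under the derivation $\partial=f\,d/df$.

The action of $\partial$ on $E$ is diagonalisable. Otherwise there are nonzero $u,u'\in E$ and $a\in\CC$ with $\partial u=au$ and $\partial u'=au'+u$. Then $d(u'/u)=df/f$, which is impossible since $df/f$ has nonzero residues. So $E$ has a basis $u_1,\dots,u_g$ with $du_j/u_j=a_j\,df/f$. Taking residues gives $\dv(u_j)=a_j\dv(f)$. The principal divisors proportional to $\dv(f)$ form a cyclic group. If $\dv(x)$ generates it, then each $u_j$ is a constant times a power of $x$.

Therefore the canonical map factors through $x:C\to\PP^1$, so $C$ is hyperelliptic and $x$ is its double cover of the line. As $\xi$ is a holomorphic differential divided by a power of $x$, it is anti--invariant. The point of $W$ was arbitrary, so $W$ is hyperelliptic, a contradiction.

\vspace{0.5em}
\textbf{(ii)} Suppose the contrary. By Baire's theorem, on a small ball in $W$ there is a fixed nontrivial orthogonal decomposition of $H^1(C,\QQ)$ into Hodge substructures. Let $H^0(\omega_C)=E_1\oplus E_2$ be the induced decomposition. The codifferential of the period map is the multiplication of differentials, so the span of $E_1\cdot E_2$ is conormal to $W$. By Hopf's lemma on bilinear maps without zero divisors, this span has dimension at least $g-1$. It consists of holomorphic quadratic differentials.

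Now $D_\xi(\alpha)$ is holomorphic at $p_i$ only if $\alpha(p_i)=0$, because $\mu_i\neq0$. Since $n\ge2$, we obtain $h^0(\omega_C(-p_1-p_2))\ge g-1$. Thus $p_1+p_2$ moves in a pencil and $(g-1)(p_1+p_2)\sim K_C$ on the whole ball. So $(g-1,g-1,0,\dots,0)\in\Lambda(W)$. This contradicts \textbf{(i)}, as $\mu$ has entries of both signs.
\end{proof}

\section{The Theta Determinant}

We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and $Y[x]=x^TYx$ for a symmetric matrix $Y$. Consider a holomorphic family of principally polarised abelian varieties $A=\CC^g/(\tau\ZZ^g+\ZZ^g)$ with a section $P$. Locally, $P$ is given by a holomorphic vector $z=\tau a+b$ with $a,b$ real. Put $Y=\operatorname{Im}\tau$ and $y=\operatorname{Im}z=Ya$. The \textit{Siegel form} and the \textit{Betti form} on the base are the semipositive forms
$$\gamma_0=-dd^c\log\det Y,\qquad\beta(P)=dd^c\left(2\pi Y^{-1}[y]\right)=\tfrac i2\,(\tau\,da+db)^T\,Y^{-1}\wedge\overline{(\tau\,da+db)}.$$
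The vector $\tau\,da+db$ is independent of the lift $z$ and additive in $P$. Hence, on any fixed tangent vector, $P\mapsto\beta(P)$ is a positive semidefinite quadratic form on the group of sections.

\vspace{0.5em}
Let $m\ge2$ be even and set $N=m^g$. The line bundle $L_m=\Ocal_A(m\Theta)$ does not depend on the choice of a symmetric theta divisor. Its sections have the basis
$$\theta_\epsilon(\tau,z)=\sum_{x\in\ZZ^g+\epsilon}\exp\left(\pi im\,\tau[x]+2\pi im\,x^Tz\right),\qquad\epsilon\in\tfrac1m\ZZ^g/\ZZ^g.$$
The normalised functions $s_\epsilon=(2m)^{g/4}(\det Y)^{1/4}e^{-\pi mY^{-1}[y]}\,\theta_\epsilon$ satisfy
\begin{equation}\label{eq: gauss}
|s_\epsilon(\tau,z)|\le(2m)^{g/4}(\det Y)^{1/4}\sum_{x\in\ZZ^g+\epsilon}e^{-\pi mY[x+a]}.
\end{equation}
They are the values, in a unitary frame, of an $L^2$--orthonormal basis of $H^0(A,L_m)$. Here $A$ carries the Haar probability measure and $L_m$ a metric with translation invariant curvature. Such a metric is unique up to a scalar, so the following quantity depends only on the isomorphism class of $(A,\Theta,P)$.

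\begin{definition}
For an integer $J\ge N$, the \textit{theta determinant} is
$$\vartheta(A,P)=\frac1N\log\sum_{0\le j_1<\dots<j_N\le J}\left|\det\big(s_\epsilon(\tau,j_lz)\big)_{\epsilon,l}\right|^2\in[-\infty,\infty).$$
\end{definition}

\begin{lemma}\label{lem: theta}
For every even $m$, the integer $J=J(g,m)$ can be chosen so that
\begin{enumerate}[label=\textbf{(\roman*)}]
\item in any family, $dd^c\vartheta\ge-\frac12\gamma_0-mJ^2\beta(P)$ wherever $\vartheta$ is finite, and
\item if $\vartheta(A,P)=-\infty$, then $P$ lies in a proper algebraic subgroup of degree at most $g!\,m^g$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part \textbf{(i)} holds for every $J$. Multiply the sum by $(\det Y)^{-N/2}\exp(2\pi mNJ^2Y^{-1}[y])$. Each term becomes the squared modulus of a holomorphic function times
$$\exp\left(2\pi m\left(NJ^2-\textstyle\sum_l j_l^2\right)Y^{-1}[y]\right).$$
So each term has plurisubharmonic logarithm, and the same is then true of the sum.

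\vspace{0.5em}
Part \textbf{(ii)} is a simple zero estimate of the kind found in \cite{Phi}. We have $\vartheta=-\infty$ exactly when some divisor in $|L_m|$ contains $0,P,\dots,JP$. This is a Zariski closed condition on the universal abelian variety with level $3$ structure. These closed sets decrease with $J$, so they stabilise, and we take $J$ in the stable range. If $\vartheta=-\infty$, then some $D\in|L_m|$ contains all nonnegative multiples of $P$. It therefore contains their Zariski closure $\Gamma$, which is a subgroup. The set $H=\bigcap_{x\in\Gamma}(D-x)$ is $\Gamma$--invariant and $0\in H\subset D$. Its stabiliser $G=\bigcap_{h\in H}(H-h)$ is thus a proper algebraic subgroup containing $P$, and it is an intersection of translates of $D$.

Start from $A$ and intersect with these translates one at a time. Cutting a component by a translate that does not contain it cannot increase the total degree with respect to $m\Theta$. Hence $(m\Theta)^{\dim G}\cdot G\le(m\Theta)^g=g!\,m^g$.
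\end{proof}

\section{The Weight Function on \texorpdfstring{$M_{g,n}$}{the Moduli Space}}

In this section we study the theta determinant on degenerating Jacobians. For $v\in\ZZ^n$ set
$$Q_i=\Ocal_C((2g-2)p_i)\otimes\omega_C^{-1}\in\Jac(C),\qquad P_v=\sum_{i=1}^nv_iQ_i.$$
Then $P_\mu=0$ on $\PP\Omega_g(\mu)$, and the locus $\{jP_v=0\}$ is the stratum of signature $(2g-2)jv$. Let $\pi_0:\Mcal_{g,n}\to\Acal_g$ be the period map and, for $1\le i\le n$, let $\pi_i:\Mcal_{g,n}\to\Mcal_{g,1}$ remember only $p_i$. With $\gamma_{WP}$ the Weil--Petersson form of $\Mcal_{g,1}$, put
$$\gamma_i=\pi_i^*\gamma_{WP},\qquad\gamma=\frac1n\sum_{i=1}^n\gamma_i.$$
The map $(\pi_1,\dots,\pi_n)$ has injective differential, so $\gamma$ is a K\"ahler form.

\begin{definition}
An \textit{arc} is a smooth $n$--pointed curve of genus $g$ over the field $\CC\{t\}[t^{-1}]$, viewed as a family over a small punctured disc. It is \textit{good} if its Jacobian has good reduction, equivalently if the monodromy on $H^1$ is trivial, and \textit{bad} otherwise.
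\end{definition}

We use the following known facts.
\begin{enumerate}[label=\textbf{(F\arabic*)}]
\item\label{F1} Near a stable curve whose nodes have smoothing parameters $t_j$, a suitable period matrix has the form $\tau=\sum_j\frac{\log t_j}{2\pi i}B_j+\tau_0$. Here $\tau_0$ is holomorphic and $B_j$ is a positive semidefinite integer matrix, which vanishes exactly for separating nodes. The matrix $Y$ is bounded below by a positive multiple of the identity, and the normalised differentials extend to a frame of the Hodge bundle \cite{Nam,FC}.
\item\label{F2} The unpointed curve of an arc acquires stable reduction after a base change $t=s^r$ with $r\le r_0:=\#\mathrm{Sp}_{2g}(\ZZ/3)$, and for a good arc one can take $r=1$ \cite{DM}. The order of the component group of the N\'eron model of its Jacobian is then the number of spanning trees of a graph with $\sum_j\ord_st_j$ edges \cite[Section 9.6]{BLR}.
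\item\label{F3} The class $12\lambda-\delta$ is ample on $\overline{M}_g$ \cite{CH}.
\item\label{F4} The Siegel and Weil--Petersson metrics are K\"ahler, have nonpositive holomorphic bisectional curvature, and have holomorphic sectional curvature bounded above by a negative constant. For the latter metric, see \cite{Wol86,Wol10}.
\item\label{F5} Every smooth real $(1,1)$--form on the stack $\overline{\Mcal}_{g,1}$ is bounded above by a multiple of $\gamma_{WP}$. This follows from Masur's expansion of the metric \cite{Mas,Wol10}.
\end{enumerate}
There are finitely many conjugacy classes of elements of finite order in $\mathrm{Sp}_{2g}(\ZZ)$. So the fixed subgroup of a nontrivial automorphism of a principally polarised abelian $g$--fold has degree at most some $d_0=d_0(g)$.

\vspace{0.5em}
By \ref{F3}, some multiple $q(12\lambda-\delta)$ has sections $f_1,f_2,\dots$ without common zeroes. Regard them as sections of $12q\lambda$ with the Hodge metric, and put $\chi=\frac1q\log\sum\|f_l\|^2$. In the charts of \ref{F1},
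\begin{equation}\label{eq: chi}
dd^c\chi\ge-12\gamma_0,\qquad\chi=\sum_j\log|t_j|^2+12\log\det Y+O(1).
\end{equation}
In the same charts, \eqref{eq: gauss} gives, uniformly in $P$,
\begin{equation}\label{eq: trivial}
\vartheta(\Jac(C),P)\le\tfrac12\log\det Y+O(1).
\end{equation}
Now $\det Y$ is bounded by a polynomial in the $\log|t_j|^{-1}$, and $\overline{M}_g$ is compact. Hence $\chi$ and $\chi+\vartheta$ are bounded above. We rescale the $f_l$ so that $\chi\le0$.

\vspace{0.5em}
The weight function is built from the two lemmas below. The first says that $\chi+\vartheta$ can be given a pole of arbitrarily high order on all bad arcs. It is essential that the coefficients of $\gamma_0$ in \eqref{eq: chi} and in Lemma \ref{lem: theta} do not grow with this order.

\begin{lemma}\label{lem: vanishing}
Given an integer $T\ge1$, there are an even integer $m$ and an integer $\ell\ge1$, depending only on $g$ and $T$, such that for all $n$, $v$ and $J$, every bad arc satisfies
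$$\chi+\vartheta(\Jac(C),\ell P_v)\le T\log|t|^2+\err.$$
The implied constant may depend on all the data, including the arc.
\end{lemma}
\begin{proof}
Put $\kappa=r_0T+1$ and $\ell=(2^{r_0T})!$, and choose an even integer
$$m\ge\max\left\{d_0\kappa^{g+1},\ 200\,g\,r_0T\right\}.$$
Write $P=\ell P_v$, make the base change $t=s^r$ of \ref{F2}, and set $e=\sum_j\ord_st_j$. Then
$$\tau=\frac{\log s}{2\pi i}B+\tau_1(s),$$
where $\tau_1$ is holomorphic and $B$ is a positive semidefinite integer matrix. As $r\le r_0$, it suffices to bound $\chi+\vartheta$ by $r_0T\log|s|^2$, up to the stated error. There are three cases.

\vspace{0.5em}
\textbf{(a)} \textit{Case of $e\ge r_0T$.} The bound follows at once from \eqref{eq: chi} and \eqref{eq: trivial}.

\vspace{0.5em}
\textbf{(b)} \textit{Case of $B=0$.} The Jacobians extend to a smooth family $\Acal$ over the $s$--disc. A generator of the Galois group of $t=s^r$ induces an automorphism of the polarised central fibre $A_0$, and this automorphism is nontrivial because the arc is bad. Let $G\subsetneq A_0$ be its fixed subgroup and let $I\subset\Ocal_{\Acal}$ be the ideal of $G$. The sections $jP$ are Galois invariant, so they all pass through $G$.

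The conormal bundle of $G$ in $\Acal$ is an extension of trivial bundles and has rank at most $g+1$. Hence $\Ocal_\Acal/I^\kappa$ has a filtration with at most $\kappa^{g+1}$ quotients, each isomorphic to $\Ocal_G$, and
$$h^0(L_m\otimes\Ocal_\Acal/I^\kappa)\le\kappa^{g+1}h^0(G,L_m)\le\kappa^{g+1}d_0\,m^{g-1}\le N.$$
In the free $\CC\{s\}$--module with basis $(\theta_\epsilon)$, the sections of $I^\kappa L_m$ therefore form a submodule of colength at most $N$. Each of them vanishes to order at least $\kappa$ along each $jP$. So the determinant of a basis of this submodule at $j_1P,\dots,j_NP$ has order at least $\kappa N$, and that of the basis $(\theta_\epsilon)$ has order at least $(\kappa-1)N$. The normalising factors are bounded, and we get $\vartheta\le r_0T\log|s|^2+O(1)$. Since $\chi\le0$, this case is settled.

\vspace{0.5em}
\textbf{(c)} \textit{Case of $B\ne0$ and $e<r_0T$.} By \ref{F2} the component group has order at most $2^e$, so it is killed by $\ell$. Thus $P$ extends to the identity component of the N\'eron model. It lifts through the exponential map, which by \ref{F1} means that we can choose $z(s)$ holomorphic at $s=0$.

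After a change of basis in $\mathrm{GL}_g(\ZZ)$, we have $B=\operatorname{diag}(B',0)$ with $B'$ positive definite. Since $\det(B'^{-1})\le1$, Minkowski's theorem allows us to assume that $(B'^{-1})_{11}\le g$. Then $B[x]\ge x_1^2/g$ for all $x\in\RR^g$. Put $\sigma=\frac1{2\pi}\log|s|^{-1}$, so that $Y=\sigma B+\operatorname{Im}\tau_1(s)$. By \ref{F1}, $\operatorname{Im}\tau_1(0)$ is positive definite on $\ker B$. Hence $\frac\sigma2B+\operatorname{Im}\tau_1(s)$ is at least $c_1$ times the identity for some $c_1>0$ and all small $s$, and
\begin{equation}\label{eq: Y}
Y[x]\ge\frac{\sigma}{2g}x_1^2+c_1|x|^2.
\end{equation}
As $Y[a]=Y^{-1}[y]$ is bounded, \eqref{eq: Y} shows that $a_1\to0$ when $s\to0$.

At least half of the characteristics $\epsilon$ have $\epsilon_1\in[\frac14,\frac34]$ modulo $\ZZ$. For these, and for small $s$, we have $|x_1+ja_1|\ge\frac15$ for all $x\in\ZZ^g+\epsilon$ and $0\le j\le J$. Then \eqref{eq: gauss} and \eqref{eq: Y} give
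$$|s_\epsilon(\tau,jz)|=O\left(\sigma^{g/4}e^{-\pi m\sigma/(50g)}\right)=O\left(\sigma^{g/4}|s|^{m/(100g)}\right).$$
The remaining $s_\epsilon$ are $O(\sigma^{g/4})$. So every determinant is $O(\sigma^{gN/4}|s|^{mN/(200g)})$, and
$$\vartheta\le\frac m{200g}\log|s|^2+O(\log\sigma)\le r_0T\log|s|^2+O(\log\sigma).\qedhere$$
\end{proof}

The second lemma compares the Betti form with the Weil--Petersson form.

\begin{lemma}\label{lem: rho}
There are a smooth function $\rho\le0$ on $\Mcal_{g,1}$ and a constant $C_1>0$ such that
$$dd^c\rho\ge\beta(Q_1)-C_1\gamma_{WP}.$$
\end{lemma}
\begin{proof}
Rigidify $L_2$ along the zero section of the universal Jacobian. Its canonical metric $e^{-4\pi Y^{-1}[y]}$ makes $[2]^*L_2\cong L_2^4$ an isometry, and $Q_1^*L_2$ has curvature $2\beta(Q_1)$. Extend $Q_1^*L_2$ to $\overline{\Mcal}_{g,1}$ and choose a smooth metric on the extension. If the canonical metric is $e^{-\rho_0}$ times the chosen one, then $2\beta(Q_1)-dd^c\rho_0$ is a smooth form on $\overline{\Mcal}_{g,1}$. Let $w\ge1$ be minus the logarithm of a smooth norm of the equation of the boundary divisor. Then $dd^cw$ also extends smoothly.

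We have $|\rho_0|\le C_2w$ for some $C_2$. This is the Silverman--Tate estimate for canonical local heights \cite{CS}, whose proof we recall. Pass to a finite \'etale cover which is a variety, and compactify the universal Jacobian so that $L_2$ extends with a smooth metric. The isomorphism $[2]^*L_2\cong L_2^4$ is algebraic, so on the closure of the graph of $[2]$ it has zeroes and poles of finite order, all lying over the boundary. The logarithm of its norm is therefore $O(w)$. Tate's telescoping series shows that the logarithm of the ratio of the canonical metric to the smooth one is $O(w)$ too. Finally, we pull back by $Q_1$, and note that changing the extension of a line bundle costs another $O(w)$.

By \ref{F5}, the function $\rho=\frac12(\rho_0-C_2w)$ has the required properties.
\end{proof}

We can now construct the weight function.

\begin{theorem}\label{thm: weight}
For every $\eta>0$ there are integers $M,R_0\ge2$, depending only on $g$ and $\eta$, with the following property. For $v\in\ZZ^n$, consider the closed set
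$$Z_v=\partial\overline{M}_{g,n}\ \cup\ \Ncal_{R_0}\ \cup\bigcup_{1\le j\le R_0}\{jP_v=0\}.$$
Pointed curves outside $Z_v$ have no nontrivial automorphisms, and there is a function $\phi\le0$ on $\overline{M}_{g,n}\setminus Z_v$ such that
\begin{enumerate}[label=\textbf{(\roman*)}]
\item $\phi$ is smooth,
\item $\phi\le\log|t|^2+\err$ on every bad arc outside $Z_v$, and
\item if $X\subset M_{g,n}$ is a closed subset such that
\begin{equation}\label{eq: close}
\|v-v'\|\le\frac1{Mn}\quad\text{for some }v'\in\Lambda(X)\otimes\RR,
\end{equation}
then $dd^c\phi\ge-\eta(\gamma_0+\gamma)$ on every complex manifold mapping to $X\setminus Z_v$.
\end{enumerate}
\end{theorem}
\begin{proof}
Choose, in this order, an integer $T\ge13/\eta$, the integers $m,\ell$ of Lemma \ref{lem: vanishing}, the integer $J$ of Lemma \ref{lem: theta}, and $M\ge 2$ with $M^2\ge C_1mJ^2\ell^2/(T\eta)$. Put $R_0=\ell\max\{g!\,m^g,d_0\}$.

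Outside $Z_v$, the point $\ell P_v$ lies in no proper algebraic subgroup $G$ of degree at most $R_0/\ell$. Indeed, if $G$ were infinite, its identity component would place the curve in $\Ncal_{R_0}$, and if $G$ were finite, $P_v$ would have order at most $R_0$. A nontrivial automorphism of a pointed curve acts nontrivially on the Jacobian and fixes $\ell P_v$, so there is none outside $Z_v$. By Lemma \ref{lem: theta}, the function
$$\phi=\frac1T\Big(\chi+\vartheta(\Jac(C),\ell P_v)\Big)+\frac{\eta}{C_1n}\sum_{i=1}^n\rho\circ\pi_i-C_3$$
is finite, hence smooth, outside $Z_v$. As $\chi+\vartheta$ is bounded above, we can choose the constant $C_3$ so that $\phi\le0$. This proves \textbf{(i)}, and \textbf{(ii)} follows from Lemma \ref{lem: vanishing} since $\rho\le0$.

For \textbf{(iii)}, the semipositive quadratic form $v\mapsto\beta(P_v)$ extends to $\RR^n$. Along $X$ it vanishes on $\Lambda(X)$, so $v'$ lies in its radical. By the Cauchy--Schwarz inequality,
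$$\beta(P_v)\le\left(\sum_{i=1}^n(v_i-v_i')^2\right)\sum_{i=1}^n\beta(Q_i)\le\frac1{M^2n}\sum_{i=1}^n\beta(Q_i).$$
Together with \eqref{eq: chi} and Lemmas \ref{lem: theta} and \ref{lem: rho}, this gives
$$dd^c\phi\ge-\frac{13}T\gamma_0+\left(\frac\eta{C_1}-\frac{mJ^2\ell^2}{TM^2}\right)\frac1n\sum_{i=1}^n\beta(Q_i)-\eta\gamma\ge-\eta(\gamma_0+\gamma).\qedhere$$
\end{proof}

\section{The Hyperbolicity Criterion}

Bisectional curvature decreases on complex submanifolds. Hence, by \ref{F4}, the Ricci curvature of a submanifold in any direction is at most the ambient holomorphic sectional curvature in that direction. So there is a rational number $0<c\le1$, depending only on $g$, such that
\begin{equation}\label{eq: ricci}
dd^c\log\det(\gamma'|_\Sigma)\ge c\,\gamma'|_\Sigma
\end{equation}
for every complex submanifold $\Sigma$ of Siegel space with $\gamma'=\gamma_0$, or of the Teichm\"uller space of $\Mcal_{g,1}$ with $\gamma'=\gamma_{WP}$. We set
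\begin{equation}\label{eq: constants}
\alpha=\frac c{48},\qquad\eta=\frac{\alpha c}2,\qquad\text{so that}\qquad(1-\alpha)c-12\alpha\ge\alpha c=2\eta,
\end{equation}
and take $M$, $R_0$, $Z_v$ and $\phi$ from Theorem \ref{thm: weight} for this $\eta$.

\begin{theorem}\label{thm: criterion}
If $v\in\ZZ^n$ and the closed subset $X\subset M_{g,n}$ satisfy \eqref{eq: close}, then $\overline X$ is hyperbolic modulo $Z_v$. Moreover, $\eta\deg f^*\lambda\le2g(S)-2$ for every nonconstant map $f:S\to\overline X$ from a smooth projective curve with $f(S)\not\subset Z_v$.
\end{theorem}

This is the combination of Lemmas \ref{lem: curves} and \ref{lem: gt} below. Throughout, $X$ and $v$ are as in the theorem. We use that $\overline{M}_{g,n}\setminus Z_v$ is smooth and carries a universal family, since its points have no automorphisms.

\subsection{Holomorphic curves}

\begin{definition}
For a tangent vector to $\overline{M}_{g,n}\setminus Z_v$, let $h_i$ be its squared length with respect to $\gamma_i$, where $0\le i\le n$. Set
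$$h=\max_{1\le i\le n}h_i,\qquad G=e^\chi h,\qquad F=e^\phi\,G^\alpha\max\{h_0,\alpha G\}^{1-\alpha}.$$
\end{definition}

Thus $F$ is the square of a continuous Finsler metric, positive on nonzero vectors. Since $\phi,\chi\le0$, we have $F\le h_0+h$. On a holomorphic curve with local coordinate $t$, we evaluate these functions on $\partial/\partial t$, so that $\gamma_i=h_i\,i\,dt\wedge d\bar t$. We define the operator $\Lcal$ by $dd^cu=(\Lcal u)\,i\,dt\wedge d\bar t$.

\begin{lemma}\label{lem: finsler}
Let $f:\Delta\to\overline X$ be holomorphic and nonconstant, with $f(\Delta)\not\subset Z_v$. Then $\log F$ extends to a subharmonic function on $\Delta$ and, in the sense of distributions,
$$\Lcal\log F\ge\eta(h_0+h)\ge\eta F.$$
\end{lemma}
\begin{proof}
We first work outside the discrete set formed by $f^{-1}(Z_v)$ and the critical points of $f$. By \eqref{eq: ricci}, we have $\Lcal\log h_i\ge ch_i$ wherever $h_i>0$. A maximum of solutions of $\Lcal u\ge ce^u$ is again a solution, so $\Lcal\log h\ge ch$. Therefore
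$$\Lcal\log G\ge ch-12h_0,\qquad\Lcal\phi\ge-\eta(h_0+h).$$
Now $F=\max\{F_1,F_2\}$, where $F_1=e^\phi G^\alpha h_0^{1-\alpha}$ and $F_2=\alpha^{1-\alpha}e^\phi G$. It suffices to prove the inequality for each $F_j$ near the points where $F_j=F$. Near a point with $F_1=F$ we have $h_0>0$, and \eqref{eq: constants} gives
$$\Lcal\log F_1\ge\big((1-\alpha)c-12\alpha\big)h_0+\alpha ch-\eta(h_0+h)\ge\eta(h_0+h).$$
At a point with $F_2=F$ we have $h_0\le\alpha h$, so $h_0<2\alpha h$ nearby. There $ch-12h_0\ge ch/2\ge2\eta(h_0+h)$, and again $\Lcal\log F_2\ge\eta(h_0+h)$.

\vspace{0.5em}
It remains to cross the discrete set. For this it is enough to show that $\log F\le\err$ near each of its points $t=0$, since a subharmonic function with such growth extends over the puncture, and the extension can only add a positive point mass to $\Lcal\log F$. At a critical point outside $f^{-1}(Z_v)$ the bound is clear. At a point of $f^{-1}(Z_v)$, the map $f$ defines an arc. The Ahlfors--Schwarz lemma on a punctured disc gives $h_i=O(|t|^{-2})$ for $0\le i\le n$.

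\begin{enumerate}[label=$\roman*)$]
\item If the arc is bad, then $\log F\le\phi-\log|t|^2+O(1)$, and Theorem \ref{thm: weight} applies.
\item If the arc is good, then the period map extends over $t=0$, so $h_0$ is bounded. By \ref{F2} the curve has stable reduction, and so each $\pi_i\circ f$ with $i\ge1$ extends to a map to the stack $\overline{\Mcal}_{g,1}$. If the stable limit of the unpointed curve is smooth, then $h$ is bounded. Otherwise it is singular of compact type, and \eqref{eq: chi} gives $e^\chi=O(|t|^2)$. In both situations $G$, and hence $F$, is bounded.\qedhere
\end{enumerate}
\end{proof}

\begin{lemma}\label{lem: curves}
Conditions \ref{kob} and \ref{pic} of Definition \ref{def: hyp} hold for $\overline X$ and $Z_v$, and so does the inequality of Theorem \ref{thm: criterion}.
\end{lemma}
\begin{proof}
Let $f$ be a holomorphic map from a hyperbolic Riemann surface to $\overline X$, with image not contained in $Z_v$. By Lemma \ref{lem: finsler} and the Ahlfors--Schwarz lemma for singular metrics \cite[Lemma 3.2]{Dem}, the metric $F|dt|^2$ is at most a constant $C(\eta)$ times the Poincar\'e metric.

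\vspace{0.5em}
For \ref{kob}, let $x\notin Z_v$ and $y\ne x$. Choose a smooth function $u$ with compact support in $\overline{M}_{g,n}\setminus Z_v$ such that $u(x)=1$ and $u(y)=0$. Then $|du|^2$ is bounded by a multiple of $F$. Hence, for every holomorphic $f:\Delta\to\overline X$, the function $u\circ f$ is Lipschitz for the Poincar\'e distance, with a constant $C'$ independent of $f$. This includes the discs contained in $Z_v$, on which $u$ vanishes. Summing over a chain of discs gives $d_{\overline X}(x,y)\ge1/C'$.

\vspace{0.5em}
For \ref{pic}, let $f:\Delta^*\to\overline X$ be nonconstant with image not contained in $Z_v$. The subharmonic function $\log F+\log|t|^2$ is bounded above near $0$, so its Laplacian has finite mass there. By Lemma \ref{lem: finsler}, $h$ is integrable near $0$. By \ref{F5}, each map $\pi_i\circ f:\Delta^*\to\overline{M}_{g,1}$ has finite area near $0$ for a Fubini--Study form, and therefore extends. Let $V$ be the Zariski closure of the image of $f$. The map $V\to(\overline{M}_{g,1})^n$ is generically finite onto its image. So for $\psi\in\CC(V)$, the function $\psi\circ f$ satisfies a monic equation whose coefficients are meromorphic at $0$, and it is thus meromorphic at $0$. Hence $f$ extends.

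\vspace{0.5em}
Finally, on a projective curve $S$, the function $F$ is a singular metric on the tangent bundle. Lemma \ref{lem: finsler} gives
$$2g(S)-2=\int_Sdd^c\log F\ge\eta\int_S\gamma_0=\eta\deg f^*\lambda.$$
The last equality holds because $\log\det Y=\err$ at the singular fibres, so the Hodge metric has no point masses.
\end{proof}

\subsection{Subvarieties}

We use the following theorem of Campana and P\u{a}un \cite{CP}, see also \cite[Theorem 1]{Sch}: \textit{a smooth projective variety is of general type if some positive tensor power of its cotangent bundle contains a big line bundle.}

\begin{lemma}\label{lem: gt}
Every irreducible subvariety $V\subset\overline X$ with $\dim V>0$ and $V\not\subset Z_v$ is of general type.
\end{lemma}
\begin{proof}
Let $\widetilde V\to V$ be a projective resolution. Choose a dense Zariski open $U\subset\widetilde V$ which embeds in $V\setminus Z_v$ and on which each $\pi_i$, for $0\le i\le n$, has constant rank $e_i$. The pullbacks of $e_i$--forms by $\pi_i$ span a subsheaf of rank one of $\Omega_U^{e_i}$. Its saturated extension $H_i\subset\Omega^{e_i}_{\widetilde V}$ is reflexive, hence a line bundle. For a local generator $\xi_i$ of $H_i$, define a smooth function $u_i$ on $U$ by
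$$\gamma_i^{e_i}=e^{u_i}\,(\sqrt{-1})^{e_i^2}\,\xi_i\wedge\overline{\xi_i}.$$
The $u_i$ are the local weights of a metric on $H_i|_U$. Applying \eqref{eq: ricci} to the local images of $\pi_i$ gives $dd^cu_i\ge c\gamma_i$. If $e_i=0$, then $H_i$ is trivial and $\gamma_i=0$, and we take $u_i=0$. Consider the $\QQ$--line bundle and the local weights
$$H=(1-\alpha)H_0+\frac\alpha n\sum_{i=1}^nH_i,\qquad u=\phi+\alpha\chi+(1-\alpha)u_0+\frac\alpha n\sum_{i=1}^nu_i.$$
Some $e_i$ is positive, so a multiple of $H$ embeds in a positive tensor power of $\Omega^1_{\widetilde V}$. It is thus enough to establish the last of the following three claims:
\begin{enumerate}[label=\textbf{(\roman*)}]
\item $dd^cu\ge\eta\gamma$ on $U$,
\item the weights $u$ extend to plurisubharmonic weights on $\widetilde V$, and
\item $H$ is big.
\end{enumerate}

Claim \textbf{(i)} follows from Theorem \ref{thm: weight}, \eqref{eq: chi} and \eqref{eq: constants}, since
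$$dd^cu\ge\big((1-\alpha)c-12\alpha-\eta\big)\gamma_0+(\alpha c-\eta)\gamma.$$

For \textbf{(ii)}, recall that plurisubharmonic functions extend across analytic sets of codimension at least two. So we only need to consider a general point of a prime divisor $D\subset\widetilde V\setminus U$. Take coordinates $(t,w)$ there, in which $U=\{t\ne0\}$. As the $H_i$ are saturated, we may assume that the forms $\xi_i$ vanish nowhere. The Ahlfors--Schwarz lemma in the coordinate directions gives
$$\gamma_i\le C\sqrt{-1}\left(|t|^{-2}dt\wedge d\bar t+\textstyle\sum_l dw_l\wedge d\bar w_l\right),\qquad\text{so}\qquad u_i\le-\log|t|^2+O(1).$$
The arcs $w=\mathrm{const}$ have the same monodromy, so they are either all bad or all good.

If they are bad, then Theorem \ref{thm: weight} gives $u\le\phi-\log|t|^2+O(1)\le\err$ on each of them. If they are good, then the Jacobian has good reduction and the curve has stable reduction at the generic point of $D$ \cite{DM}. So near our general point, $\pi_0$ extends to $\Acal_g$ and the other $\pi_i$ extend to $\overline{\Mcal}_{g,1}$. In particular $u_0$ is bounded above. Either the stable curves over $D$ are smooth and all the $u_i$ are bounded above, or they are singular and $\chi\le\log|t|^2+O(1)$. In both situations $u$ is bounded above.

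In all cases, $u(\cdot,w)$ extends to a subharmonic function across $t=0$ for each $w$. By the maximum principle, $u(t,w)\le\max_{|t'|=\varepsilon}u(t',w)$ for $|t|\le\varepsilon$, where $\varepsilon$ is a fixed small radius. Hence $u$ is locally bounded above along $D$, and it extends.

\vspace{0.5em}
For \textbf{(iii)}, let $\gamma_{FS}$ be the pullback of a Fubini--Study form by the morphism $\widetilde V\to(\overline{M}_{g,1})^n$. This morphism is generically finite onto its image, so the class of $\gamma_{FS}$ is big. By \textbf{(i)}, \textbf{(ii)} and \ref{F5}, the class $c_1(H)$ contains a positive current which dominates $\varepsilon'\gamma_{FS}$ on $U$ for some $\varepsilon'>0$. The smooth form $\gamma_{FS}$ has no mass outside $U$, so the domination holds on all of $\widetilde V$. Thus $c_1(H)$ is the sum of a big class and a pseudoeffective class.
\end{proof}

\section{Differential Strata with Large Orders}

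We finish by applying Theorem \ref{thm: criterion} to suitable vectors $v$. Fix an integer
$$R\ge\max\left\{(2g-2)R_0M,\ 1/\eta\right\}$$
depending only on $g$.

\begin{proof}[Proof of Theorem \ref{thm: uniform}]
One entry of $\mu/\|\mu\|$ equals $\pm1$. Dirichlet's approximation theorem, applied to the other $n-1$ entries, gives an integer $1\le q\le(Mn)^{n-1}$ and a vector $v\in\ZZ^n$ with
$$\left\|v-\frac{q}{\|\mu\|}\,\mu\right\|\le\frac1{Mn},\qquad\|v\|=q.$$
So $v$ and $X=\PP\Omega_g(\mu)$ satisfy \eqref{eq: close}. For $1\le j\le R_0$, the locus $\{jP_v=0\}$ is the stratum of signature $\nu=(2g-2)jv$, and
$$0<\|\nu\|\le(2g-2)R_0(Mn)^{n-1}\le(Rn)^n.$$
Hence $Z_v\subset Z_{g,n}$, and both assertions follow from Theorem \ref{thm: criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $W$ be a nonhyperelliptic component. The conditions of Definition \ref{def: hyp} pass to closed subvarieties, so by Theorem \ref{thm: uniform} we only need to check that $W\not\subset Z_{g,n}$. Theorem \ref{thm: indep} shows that $W\not\subset\Ncal_R$. It also shows that if $W\subset\PP\Omega_g(\nu)$ with $\nu\neq0$, then $\nu\in\ZZ\mu$, and so $\|\nu\|\ge\|\mu\|>(Rn)^n$. As $W$ is irreducible, it is not contained in $Z_{g,n}$.
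\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: lattices}]
Let $V$ be as in the statement. Put $E=\Lambda(V)\otimes\RR$ and $\Lambda'=E\cap\ZZ^n$. Suppose that $v\in\ZZ^n$ has Euclidean distance at most $1/(Mn)$ from $E$. Theorem \ref{thm: criterion}, applied to $X=V$, forces $V\subset Z_v$. Since $V$ is irreducible and not contained in $\Ncal_R$, we have $jP_v=0$ on $V$ for some $1\le j\le R_0$. Hence $(2g-2)R_0!\,v\in\Lambda(V)$, and in particular $v\in E$. This has two consequences.

First, the orthogonal projection of $\ZZ^n$ to $E^\perp$ is a lattice without nonzero vectors of length at most $1/(Mn)$. By Minkowski's theorem, its covolume is bounded below in terms of $g$ and $n$. This covolume is the reciprocal of the covolume of $\Lambda'$ in $E$. There are finitely many sublattices of $\ZZ^n$ of bounded covolume, so there are finitely many possibilities for $\Lambda'$.

Second, taking $v\in\Lambda'$ gives $(2g-2)R_0!\,\Lambda'\subset\Lambda(V)\subset\Lambda'$. Each $\Lambda'$ therefore leaves finitely many possibilities for $\Lambda(V)$.
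\end{proof}

\begin{thebibliography}{CCM24}

\bibitem[Bar18]{Bar} I. Barros, \emph{Uniruledness of strata of holomorphic differentials in small genus}, Adv. Math. \textbf{333} (2018).

\bibitem[BCM24]{BCM} A. Bud, D. Chen and M. M\"oller, \emph{The Kodaira dimension of even spin strata of Abelian differentials}, arXiv:2410.18719.

\bibitem[BLR90]{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[Boi15]{Boi} C. Boissy, \emph{Connected components of the strata of the moduli space of meromorphic differentials}, Comment. Math. Helv. \textbf{90} (2015).

\bibitem[Bru20]{Bru} Y. Brunebarbe, \emph{Increasing hyperbolicity of varieties supporting a variation of Hodge structures with level structures}, arXiv:2007.12965.

\bibitem[BT18]{BT} B. Bakker and J. Tsimerman, \emph{The geometric torsion conjecture for abelian varieties with real multiplication}, J. Differential Geom. \textbf{109} (2018).

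\bibitem[Bud21]{Bud} A. Bud, \emph{Maximal gonality on strata of differentials and uniruledness of strata in low genus}, Bull. Lond. Math. Soc. \textbf{53} (2021).

\bibitem[CCM24]{CCM} D. Chen, M. Costantini and M. M\"oller, \emph{On the Kodaira dimension of moduli spaces of Abelian differentials}, Camb. J. Math. \textbf{12} (2024).

\bibitem[CH88]{CH} M. Cornalba and J. Harris, \emph{Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{21} (1988).

\bibitem[CP19]{CP} F. Campana and M. P\u{a}un, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019).

\bibitem[CR26]{CR} B. Carasca and V. Robu, \emph{Unirationality of meromorphic differential strata}, arXiv:2611.20182.

\bibitem[CS93]{CS} G. Call and J. Silverman, \emph{Canonical heights on varieties with morphisms}, Compositio Math. \textbf{89} (1993).

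\bibitem[Dem97]{Dem} J.-P. Demailly, \emph{Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials}, Proc. Sympos. Pure Math. \textbf{62}, Part 2 (1997).

\bibitem[DM69]{DM} P. Deligne and D. Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES \textbf{36} (1969).

\bibitem[FC90]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[FV14]{FV} G. Farkas and A. Verra, \emph{The geometry of the moduli space of odd spin curves}, Ann. of Math. \textbf{180} (2014).

\bibitem[Gen18]{Gen} Q. Gendron, \emph{The Deligne--Mumford and the incidence variety compactifications of the strata of $\Omega\Mcal_g$}, Ann. Inst. Fourier \textbf{68} (2018).

\bibitem[GG80]{GrGr} M. Green and P. Griffiths, \emph{Two applications of algebraic geometry to entire holomorphic mappings}, The Chern Symposium 1979, Springer, 1980.

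\bibitem[GG26]{GaGu} Z. Gao and K. Gu, \emph{Uniformity in rational torsion and small points on abelian varieties}, arXiv:2608.22285.

\bibitem[HM82]{HM} J. Harris and D. Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. \textbf{67} (1982).

\bibitem[HS88]{HS} M. Hindry and J. Silverman, \emph{The canonical height and integral points on elliptic curves}, Invent. Math. \textbf{93} (1988).

\bibitem[Lan86]{Lan} S. Lang, \emph{Hyperbolic and Diophantine analysis}, Bull. Amer. Math. Soc. \textbf{14} (1986).

\bibitem[LY26]{LY} N. Looper and J. W. Yap, \emph{Uniform boundedness of small points on abelian varieties over function fields}, arXiv:2603.23396.

\bibitem[Mas76]{Mas} H. Masur, \emph{The extension of the Weil--Petersson metric to the boundary of Teichm\"uller space}, Duke Math. J. \textbf{43} (1976).

\bibitem[Nad89]{Nad} A. Nadel, \emph{The nonexistence of certain level structures on abelian varieties over complex function fields}, Ann. of Math. \textbf{129} (1989).

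\bibitem[Nam76]{Nam} Y. Namikawa, \emph{A new compactification of the Siegel space and degeneration of abelian varieties I, II}, Math. Ann. \textbf{221} (1976).

\bibitem[Phi86]{Phi} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France \textbf{114} (1986).

\bibitem[Pol06]{Pol} A. Polishchuk, \emph{Moduli spaces of curves with effective $r$-spin structures}, Contemp. Math. \textbf{403} (2006).

\bibitem[Rou16]{Rou} E. Rousseau, \emph{Hyperbolicity, automorphic forms and Siegel modular varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

\bibitem[Sch17]{Sch} C. Schnell, \emph{On a theorem of Campana and P\u{a}un}, \'Epijournal G\'eom. Alg\'ebrique \textbf{1} (2017), Art. 8.

\bibitem[Wol86]{Wol86} S. Wolpert, \emph{Chern forms and the Riemann tensor for the moduli space of curves}, Invent. Math. \textbf{85} (1986).

\bibitem[Wol10]{Wol10} S. Wolpert, \emph{Families of Riemann surfaces and Weil--Petersson geometry}, CBMS Regional Conf. Ser. in Math. \textbf{113}, Amer. Math. Soc., 2010.

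\end{thebibliography}
\end{document}
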